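\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Milnor's conjecture for hyperk\"ahler four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fundamental groups of complete hyperk\"ahler four-manifolds are known when the curvature is square integrable. We determine them with no assumption on curvature, volume growth or topology. If such a manifold is not flat, then its fundamental group has order at most three, and this bound is sharp. In particular, Milnor's finite generation conjecture holds for these manifolds. The proof rests on a pointwise positivity property of the equivariant index density of a Dirac operator. The same property shows that every parabolic complete hyperk\"ahler four-manifold has square integrable curvature.
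\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Background}

Milnor \cite{Milnor} conjectured in 1968 that a complete Riemannian manifold with nonnegative Ricci curvature has a finitely generated fundamental group. This is true in dimensions up to three \cite{Liu, Pan}. It is also true if the volume growth is Euclidean \cite{Anderson90, Li} or linear \cite{Sormani}. Wilking \cite{Wilking} reduced the general case to abelian groups. Bru\`e, Naber and Semola \cite{BNS1, BNS2} then found counterexamples in all dimensions from six on. Their metrics are not Ricci-flat, and as far as we know, the conjecture is open for Ricci-flat manifolds in every dimension from four on.

The best understood Ricci-flat manifolds are the hyperk\"ahler four-manifolds. The complete, noncompact ones fall into two classes, according to the \emph{energy} $\int |\Rm|^2$.
\begin{enumerate}
\item Manifolds of finite energy are called gravitational instantons. Building on estimates by Cheeger and Tian \cite{CT}, Sun and Zhang \cite{SZ} showed that they have one of six asymptotic geometries. Each type has been classified or compactified \cite{Kronheimer, Minerbe, CC1, CC2, CC3, CV, HSVZ}, and the fundamental groups can be read off from these results.
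\item Manifolds of infinite energy were first constructed by Anderson, Kronheimer and LeBrun \cite{AKL}. Their examples have infinitely generated second homology. The volume growth exponent can be any number between three and four \cite{Hattori11}, and the tangent cone at infinity need not be unique \cite{Hattori17}. No classification is known to us.
\end{enumerate}
An infinite cover of a non-flat manifold always has infinite energy. So the theory of gravitational instantons cannot be applied to a universal cover until the fundamental group is known to be finite. We have found no proof of finite generation in the literature that does not make an extra assumption.

\subsection*{The main result}

We prove that the fundamental group of a complete, non-flat hyperk\"ahler four-manifold is trivial, $\Z/2$ or $\Z/3$. This is Theorem \ref{thm main}. All three groups occur. The flat manifolds are quotients of $\R^4$ by groups of translations, so Milnor's conjecture follows for all complete hyperk\"ahler four-manifolds.

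The argument depends on whether the universal cover is parabolic, that is, on whether it lacks a positive Green's function. Theorem \ref{thm curv} states that parabolic manifolds have finite energy. It also gives a weighted $L^2$ bound for the curvature of all the others. Table \ref{table intro} lists the cases.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
Universal cover & Finite energy & Infinite energy\\
\hline
parabolic & $|\pi_1|\leq 3$, by \cite{SZ, CC3, CV, HSVZ} & does not occur, Theorem \ref{thm curv}\\
\hline
nonparabolic & $|\pi_1|\leq 2$, by \cite{SZ, Kronheimer, Minerbe, CC2} & $|\pi_1|\leq 2$, Theorem \ref{thm main}\\
\hline
\end{tabular}
\caption{Complete, noncompact, non-flat hyperk\"ahler four-manifolds}
\label{table intro}
\end{table}

The classification of gravitational instantons is used only to obtain the number three. Finiteness of the fundamental group is proved without it.

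Our method is specific to dimension four, and we do not settle Milnor's conjecture for hyperk\"ahler manifolds of higher dimension. For Ricci-flat K\"ahler surfaces that are not hyperk\"ahler, we obtain only the partial result in Corollary \ref{cor half flat}.

\subsection*{The Lefschetz density}

The deck group acts properly on the universal cover $X$, but the group and the quotient may both be noncompact. So a deck transformation $g$ has no Lefschetz number in the usual sense. We work with the density whose integral would be that number. Let $K_t$ and $Q_t$ be the heat kernels on functions and on one-forms, and set
\[
f^g_t(x) = K_t(x,gx) - \tfrac14 \tr\bigl(Q_t(x,gx)\, g_*\bigr).
\]
This function is nonnegative, and it satisfies
\begin{equation}\label{eq intro}
\Delta \bigl[ K_t(x,gx)\bigr] = 2\,\partial_t f^g_t(x).
\end{equation}
For $g=1$, integrating over $t$ bounds the energy. For $g\neq 1$, it shows that the Green's function $G(x,gx)$ is independent of $x$.

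The ingredients of \eqref{eq intro} are classical. The time derivative of an index density is a divergence, and this has been used in index theory on open manifolds since the work of Callias \cite{Callias}. On self-dual backgrounds, vector propagators can be expressed in scalar ones, see \cite{BCCL, HP}. Green's functions of particular hyperk\"ahler four-manifolds were computed by Page \cite{Page} and Atiyah \cite{Atiyah}. Here the divergence is the Laplacian of a positive function and the density has a sign. This lets us use potential theory in place of information about the ends.

\subsection*{Overview}

Section \ref{sec prelim} collects the published results we use. In Section \ref{sec density}, we prove \eqref{eq intro} and state the theorems. The curvature estimates are proved in Section \ref{sec curv}. The deck group is analysed in Section \ref{sec deck}.

\section{Preliminaries}\label{sec prelim}

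Manifolds are connected. We write $\Delta = \tr \nabla^2$, and identify vectors with one-forms through the metric. The volume of the ball $B(x,r)$ is $V(x,r)$, and $\avg_B$ denotes the mean over a set $B$. The letter $C$ stands for positive universal constants.

\subsection{Hyperk\"ahler four-manifolds}

A four-manifold is \emph{hyperk\"ahler} if it has a Riemannian metric and parallel orthogonal complex structures $I_1$, $I_2$ and $I_3 = I_1I_2$. We set $I_0=1$. Such a metric is Ricci-flat. So on one-forms, $\Delta = -(dd^*+d^*d)$, and $\Delta$ commutes with each $I_a$.

We choose the orientation for which the K\"ahler forms $\omega_1,\omega_2,\omega_3$ span $\Lambda^+$. If two-forms are viewed as skew endomorphisms $A$, then the projection onto $\Lambda^-$ is
\begin{equation}\label{eq proj}
A\mapsto \frac14\sum_{a=0}^3 I_aAI_a^{-1}.
\end{equation}

An \emph{automorphism} is an isometry that preserves each $I_a$. Deck transformations of covers of hyperk\"ahler manifolds are automorphisms.

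\begin{lemma}\label{lem flat}
A complete, flat hyperk\"ahler four-manifold is of the form $\R^4/\Lambda$, for a discrete group of translations $\Lambda$. Its automorphisms without fixed points are translations.
\end{lemma}
\begin{proof}
The linear part $A$ of an automorphism of $\R^4$ is right multiplication by a unit quaternion. If $A\neq 1$, then $A-1$ is invertible, and the automorphism has a fixed point. Apply this to deck transformations and to lifts of automorphisms.
\end{proof}

\subsection{Heat kernels}

Let $X$ be a complete, Ricci-flat four-manifold. By the Bishop--Gromov theorem, $V(x,r)/r^4$ is nonincreasing in $r$ and at most $\pi^2/2$. In particular,
\begin{equation}\label{eq BG}
V(o,r)\leq \bigl(1+d(o,x)/r\bigr)^4\, V(x,r).
\end{equation}

Let $K_t(x,y)$ be the heat kernel on functions, and write $d=d(x,y)$. The estimates of Li and Yau \cite{LY} give
\begin{gather}
\frac{C^{-1}}{V(x,\sqrt t)}\,e^{-d^2/3t}\leq K_t(x,y)\leq \frac{C}{V(x,\sqrt t)}\,e^{-d^2/5t}, \label{eq LY}\\
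|d_xK_t(x,y)|+|d_yK_t(x,y)|\leq \frac{C}{\sqrt t\, V(x,\sqrt t)}\,e^{-d^2/Ct}.\label{eq grad}
\end{gather}
By Cheeger and Yau \cite{ChY},
\begin{equation}\label{eq CY}
K_t(x,y)\geq (4\pi t)^{-2}e^{-d^2/4t}.
\end{equation}

Let $Q_t(x,y)\colon T_yX\to T_xX$ be the kernel of $e^{t\Delta}$ on one-forms. Since $X$ is complete, $de^{t\Delta} = e^{t\Delta}d$ on compactly supported functions. Since $\Ric=0$, Kato's inequality \cite{HSU} bounds the operator norm of $Q_t$:
\begin{equation}\label{eq Kato}
\|Q_t(x,y)\|\leq K_t(x,y).
\end{equation}
As $t\downarrow 0$, both kernels tend to zero away from the diagonal. On the diagonal, one has \cite{Gilkey}
\begin{equation}\label{eq expansion}
\begin{split}
K_t(x,x)&=(4\pi t)^{-2}\Bigl(1+\tfrac{1}{180}|\Rm|^2t^2+O(t^3)\Bigr),\\
\tr Q_t(x,x)&=(4\pi t)^{-2}\Bigl(4+\bigl(\tfrac{4}{180}-\tfrac1{12}\bigr)|\Rm|^2t^2+O(t^3)\Bigr).
\end{split}
\end{equation}
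Here $|\Rm|^2=\sum R_{ijkl}^2$. These statements hold locally uniformly, with all derivatives.

For a function $\varphi\geq 0$, we write $P_t\varphi(x)=\int_X K_t(x,y)\varphi(y)\,dy$. By \eqref{eq LY} and volume doubling,
\begin{equation}\label{eq avg}
\avg_{B(o,R)}\varphi\leq C\,P_t\varphi(x)\qquad\text{if $x\in B(o,R)$ and $R^2/2\leq t\leq R^2$.}
\end{equation}

\begin{lemma}\label{lem super}
Suppose $X$ is noncompact. Let $w,a,b\geq 0$ be smooth functions with $\Delta w\leq b-a$. Then for all $T>0$,
\[
P_Tw+\int_0^TP_ta\,dt\leq w+\int_0^TP_tb\,dt.
\]
\end{lemma}
\begin{proof}
Let $K^\Omega_t$ be the Dirichlet heat kernel of a smooth, bounded domain $\Omega$. Its outward normal derivative is nonpositive. So by Green's formula,
\[
\frac{d}{dt}\int_\Omega K_t^\Omega(x,y)w(y)\,dy\leq \int_\Omega K^\Omega_t(x,y)(b-a)(y)\,dy.
\]
Integrate over $t$ and move the term with $a$ to the left. Then let $\Omega$ exhaust $X$, and use monotone convergence.
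\end{proof}

\subsection{Green's functions}

A noncompact $X$ is \emph{parabolic} if
\[
\int_1^\infty \frac{dt}{V(o,\sqrt t)}=\infty.
\]
By \eqref{eq LY}, this is equivalent to $\int_1^\infty K_t(o,o)\,dt=\infty$. If $X$ is nonparabolic, then it has the Green's function
\[
G(x,y)=\int_0^\infty K_t(x,y)\,dt.
\]
By \eqref{eq LY} and interior estimates, the integral converges locally uniformly off the diagonal, with all derivatives. Also, $G(x,y)\to 0$ as $y\to\infty$. By \eqref{eq CY} and \eqref{eq LY},
\begin{equation}\label{eq G lower}
G(x,y)\geq \frac{1}{4\pi^2d^2}\qquad\text{and}\qquad G(x,y)\geq \frac{d^2}{C\,V(x,d)}.
\end{equation}

We use three facts about harmonic functions $u$ when $\Ric\geq 0$.
\begin{itemize}
\item If $u$ is positive on $X$, then it is constant \cite{Yau}.
\item If $u$ is positive on $B(x,2r)$, then $|du|\leq Cu/r$ on $B(x,r)$ \cite{CgY}.
\item One has $u(x)^2\leq C\avg_{B(x,r)}u^2$ \cite{LS}.
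\end{itemize}

\begin{lemma}\label{lem strict}
Suppose $X$ is nonparabolic and $\Rm(o)\neq 0$. Then
\[
\liminf_{y\to\infty}\,4\pi^2d(o,y)^2\,G(o,y)>1.
\]
\end{lemma}
\begin{proof}
Set $r=d(o,\cdot)$ and $w=G(o,\cdot)-(4\pi^2r^2)^{-1}$. Then $w\geq 0$, and $w$ is superharmonic on $X\setminus\{o\}$ by Laplacian comparison. By \eqref{eq expansion}, the inequality \eqref{eq CY} is strict at $x=y=o$ for small $t$. Hence $w>0$ on a small sphere around $o$, so $w\geq\varepsilon G(o,\cdot)$ there for some $\varepsilon\in(0,1)$. Because $G(o,\cdot)$ vanishes at infinity, the minimum principle gives the same inequality outside this sphere. Thus $4\pi^2r^2G(o,\cdot)\geq(1-\varepsilon)^{-1}$ outside the sphere.
\end{proof}

\subsection{Manifolds with small or finite energy}

We need the $\varepsilon$-regularity theorem for noncollapsed Einstein metrics \cite{Anderson89}. It states that for every $v>0$, there are $\varepsilon_v, C_v>0$ such that on a complete, Ricci-flat four-manifold,
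\begin{equation}\label{eq eps}
V(x,1)\geq v\ \text{ and }\int_{B(x,1)}|\Rm|^2\leq\varepsilon_v\quad\Longrightarrow\quad |\Rm(x)|^2\leq C_v\int_{B(x,1)}|\Rm|^2.
\end{equation}

The next result is used only for the sharp bound in the parabolic case. Rational elliptic surfaces are understood to be relatively minimal and to have a section.

\begin{theorem}[\cite{SZ, CC1, CC3, CV, HSVZ}]\label{thm instantons}
A complete, noncompact, non-flat hyperk\"ahler four-manifold of finite energy is of type ALE, ALF, ALG, ALH, ALG$^*$ or ALH$^*$. In the first two cases, its volume growth is quartic and cubic, respectively. In the other four cases, it is diffeomorphic to the complement of a fibre in a rational elliptic surface.
\end{theorem}

The list of types is due to Sun and Zhang. The compactifications are due to Chen and Chen for ALG and ALH, to Chen and Viaclovsky for ALG$^*$, and to Hein, Sun, Viaclovsky and Zhang for ALH$^*$.

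\begin{lemma}\label{lem RES}
If $F$ is a fibre of a rational elliptic surface $S$, then $\pi_1(S\setminus F)$ has order at most three.
\end{lemma}
\begin{proof}
The fibration $S\setminus F\to\C$ has no multiple fibres. So $\pi_1(S\setminus F)$ is a quotient of the fundamental group of a smooth fibre \cite[Lemma 1.5]{Nori}, and it is abelian. By duality,
\[
H_1(S\setminus F)\cong H^3(S,F)\cong\operatorname{coker}\bigl(H^2(S)\to H^2(F)\bigr).
\]
The order of this group is the index of the lattice spanned by the components of $F$ in its saturation in $H_2(S)$.

Let $O$ be a section. Then $H_2(S)=\langle F,O\rangle\oplus E_8(-1)$. The components of $F$ span $\Z F\oplus L$, where $L\subset E_8(-1)$ is spanned by the components that miss $O$. The lattice $L$ is zero or an irreducible root lattice of rank at most eight, so $|\det L|\leq 9$. The square of the index divides $\det L$.
\end{proof}

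\section{The Lefschetz density and the main result}\label{sec density}

In this section, $X$ is a complete hyperk\"ahler four-manifold.

\subsection{A Dirac operator}

Consider the operator
\[
D\colon\Omega^1(X)\to C^\infty(X)^4,\qquad D\alpha=\bigl(d^*I_a^{-1}\alpha\bigr)_{a=0}^3.
\]
It is a twisted Dirac operator. The following computation of $D^*D$ is the step in which dimension four is essential.

\begin{lemma}\label{lem Dirac}
On one-forms, $\sum_{a=0}^3I_a\,dd^*I_a^{-1}=-\Delta$.
\end{lemma}
\begin{proof}
In an orthonormal frame,
\[
dd^*\alpha=-\sum_{i,j}\langle\nabla^2_{e_i,e_j}\alpha,e_j\rangle\, e_i.
\]
The part of $\nabla^2$ that is antisymmetric in $i$ and $j$ contributes a multiple of $\Ric(\alpha)=0$. So we may replace $\nabla^2_{e_i,e_j}$ by its symmetrisation $\nabla^2_{(ij)}$. Since the $I_a$ are parallel,
\[
\sum_aI_a\,dd^*I_a^{-1}\alpha=-\sum_{i,j}A_{ij}\nabla^2_{(ij)}\alpha,\qquad\text{where }A_{ij}\beta=\sum_a\langle\beta,I_ae_j\rangle I_ae_i.
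\]
For a unit vector $v$, the four vectors $I_av$ form an orthonormal basis. By polarisation, $A_{ij}+A_{ji}=2\delta_{ij}$, and the claim follows.
\end{proof}

\subsection{The Lefschetz density}

Let $g$ be an automorphism of $X$. Set
\[
k_t(x,y)=K_t(x,gy),\qquad u^g_t(x)=k_t(x,x),\qquad q_t(x)=Q_t(x,gx)\circ g_*\in\End(T_xX).
\]
We write $d_1$ and $d_2$ for the derivatives of $k_t$ in its first and second variables.

\begin{definition}
The \emph{Lefschetz density} of $g$ is the function
\[
f^g_t=u^g_t-\tfrac14\tr q_t.
\]
We also define the one-form $\eta^g_t=(d_1k_t-d_2k_t)|_{x=y}$.
\end{definition}

Up to a constant factor, $f^g_t$ is the pointwise supertrace of the heat kernel of $D$, twisted by $g$.

\begin{proposition}\label{prop identities}
For all $t>0$, we have $0\leq f^g_t\leq 2u^g_t$, and
\begin{align}
\Delta u^g_t&=2\,\partial_tf^g_t,\label{eq id1}\\
d^*\eta^g_t&=0,\label{eq id2}\\
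d^-\eta^g_t&=-\tfrac12\,\partial_t(q_t-q_t^*).\label{eq id3}
\end{align}
Here $d^-\eta^g_t$ is the anti-self-dual part of $d\eta^g_t$, viewed as a skew endomorphism.
\end{proposition}
\begin{proof}
The inequalities follow from \eqref{eq Kato}.

Define $p_t(x)\in\End(T_xX)$ by $\langle v,p_tw\rangle=d_1d_2k_t(v,w)$, with $v$ in the first variable and $w$ in the second. The operator $de^{t\Delta}d^*=e^{t\Delta}dd^*$ has kernel $d_xd_yK_t(x,y)$. So Lemma \ref{lem Dirac} gives
\[
\sum_aI_a\,(d_xd_yK_t)\,I_a^{-1}=-\partial_tQ_t.
\]
Evaluate this at $(x,gx)$ and compose with $g_*$, which commutes with each $I_a$. We obtain
\begin{equation}\label{eq pq}
\sum_aI_a\,p_t\,I_a^{-1}=-\partial_tq_t.
\end{equation}
In particular, $\tr p_t=-\frac14\partial_t\tr q_t$. The function $k_t$ solves the heat equation in each variable. Hence
\[
\Delta u_t^g=2\,\partial_tu^g_t+2\tr p_t=2\,\partial_tf^g_t.
\]

Let $\nabla_1^2$ and $\nabla_2^2$ be the Hessians in the two variables. Differentiating along the diagonal gives
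\[
(\nabla_v\eta^g_t)(w)=\nabla_1^2k_t(v,w)-\nabla^2_2k_t(v,w)+\langle(p_t-p_t^*)v,w\rangle.
\]
The trace of this expression is $\partial_tk_t-\partial_tk_t=0$, which proves \eqref{eq id2}. Its antisymmetrisation shows that $d\eta^g_t$ corresponds to $2(p_t-p_t^*)$. So \eqref{eq id3} follows from \eqref{eq proj} and \eqref{eq pq}.
\end{proof}

We will integrate \eqref{eq id1} in two cases. If $g=1$, then by \eqref{eq expansion},
\[
f_0:=\lim_{t\downarrow0}f^1_t=\frac{|\Rm|^2}{768\pi^2}.
\]
The function
\[
m_T(x)=\int_0^T\bigl(K_t(x,x)-(4\pi t)^{-2}\bigr)\,dt
\]
is smooth by \eqref{eq expansion}, and nonnegative by \eqref{eq CY}. It satisfies
\begin{equation}\label{eq mT}
\Delta m_T=2\,(f_T^1-f_0).
\end{equation}

If $g$ has no fixed points, then $u^g_t$ and $f^g_t$ tend to zero as $t\downarrow 0$. So the function
\[
h^g_T(x)=\int_0^TK_t(x,gx)\,dt
\]
is smooth and positive, and it satisfies
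\begin{equation}\label{eq hT}
\Delta h^g_T=2f^g_T\geq0.
\end{equation}

\subsection{The main result}

\begin{theorem}\label{thm main}
Let $M$ be a complete hyperk\"ahler four-manifold.
\begin{enumerate}
\item If $M$ is flat, then $\pi_1(M)\cong\Z^r$ for some $r\leq4$.
\item If $M$ is not flat, then $\pi_1(M)$ has order at most three. If in addition its universal cover is noncompact and nonparabolic, then $\pi_1(M)$ has order at most two.
\end{enumerate}
In particular, $\pi_1(M)$ is finitely generated.
\end{theorem}

\begin{example}
Both bounds are attained. The Atiyah--Hitchin manifold \cite{AH} has cubic volume growth and fundamental group $\Z/2$. The complement of a smooth cubic curve in $\C P^2$ has fundamental group $\Z/3$, and it carries the complete hyperk\"ahler metric of Tian and Yau \cite{TY}.
\end{example}

The proof uses the following estimates, which do not involve a group action.

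\begin{theorem}\label{thm curv}
Let $X$ be a complete, noncompact hyperk\"ahler four-manifold.
\begin{enumerate}
\item If $X$ is parabolic, then $\int_X|\Rm|^2\leq C$, for a universal constant $C$.
\item If $X$ is nonparabolic, then $m(o):=\lim_{T\to\infty}m_T(o)$ is finite for all $o\in X$. For all $R>0$,
\[
\int_XG(o,x)\,|\Rm(x)|^2\,dx\leq384\pi^2\,m(o)\qquad\text{and}\qquad\avg_{B(o,R)}|\Rm|^2\leq\frac{C\,m(o)}{R^2}.
\]
\end{enumerate}
\end{theorem}

Suppose that an oriented Riemannian four-manifold $N$ is Ricci-flat and has vanishing self-dual Weyl tensor. Ricci-flat K\"ahler surfaces are examples. Then the bundle $\Lambda^+$ is flat, so it has a holonomy representation $\rho\colon\pi_1(N)\to SO(3)$.

\begin{corollary}\label{cor half flat}
If such a manifold $N$ is complete and not flat, then $\ker\rho$ has order at most three. The group $\pi_1(N)$ is finite if $\rho$ has finite image, or if $N$ is parabolic.
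\end{corollary}

\subsection{Idea of the proof}

Theorem \ref{thm curv} comes from \eqref{eq mT}. That equation exhibits $|\Rm|^2$ as minus the Laplacian of a nonnegative function, up to an error that is small for large $T$. In the parabolic case, this forces the energy to be finite. Energy is multiplicative in covers, so the deck group is finite as well.

In the nonparabolic case, we let $T\to\infty$ in \eqref{eq hT}. We find that $G(x,gx)$ is a positive harmonic function of $x$, and hence constant. Its value can therefore be computed at infinity. At most distant points, each deck transformation has bounded displacement, and the manifold is close to $\R^4$ or $\R^3\times S^1$. So the deck group embeds into one of these two groups.

Elements of infinite order are excluded by comparing the value of $G(o,g^no)$ found in this way with Lemma \ref{lem strict} and Theorem \ref{thm curv}. Torsion is controlled by the one-form $\int_0^\infty\eta^g_t\,dt$. This form is exact on the universal cover, while its limit on $\R^3\times S^1$ has a nonzero period if $g$ has finite order greater than two.

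\section{Estimating the curvature}\label{sec curv}

Let $X$ be a complete, noncompact hyperk\"ahler four-manifold.

\subsection{The basic inequality}

\begin{lemma}\label{lem basic}
For all $o\in X$ and $T>0$,
\[
2\int_0^TP_tf_0(o)\,dt\leq m_T(o)+\frac{C\,T}{V(o,\sqrt T)}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq mT}, we can apply Lemma \ref{lem super} with $w=m_T$, $a=2f_0$ and $b=2f^1_T$. It remains to show that $P_tf^1_T(o)\leq C/V(o,\sqrt T)$ for $t\leq T$.

By Proposition \ref{prop identities}, \eqref{eq LY} and \eqref{eq BG}, we have for $t\leq T$,
\[
f^1_T(x)\leq2K_T(x,x)\leq\frac{C}{V(o,\sqrt T)}\Bigl(1+\frac{d(o,x)}{\sqrt t}\Bigr)^4.
\]
The integral of $K_t(o,x)(1+d(o,x)/\sqrt t)^4$ over $x$ is at most $C$. This follows from \eqref{eq LY} and volume doubling, by summing over dyadic annuli.
\end{proof}

\subsection{Proof of Theorem \ref{thm curv}}

Set
\[
A(T)=\int_1^T\frac{dt}{V(o,\sqrt t)}.
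\]
The integrand is nonincreasing. So for $T\geq2$,
\begin{equation}\label{eq AT}
\frac{T}{V(o,\sqrt T)}\leq2\bigl(A(T)-A(T/2)\bigr).
\end{equation}
By \eqref{eq LY}, we also have $m_T(o)\leq m_1(o)+CA(T)$.

Suppose that $X$ is parabolic, so that $A(T)\to\infty$. Fix $R\geq1$. If $x\in B(o,R)$ and $t\geq R^2$, then $K_t(o,x)\geq C^{-1}/V(o,\sqrt t)$. So Lemma \ref{lem basic} gives, for large $T$,
\[
C^{-1}\bigl(A(T)-A(R^2)\bigr)\int_{B(o,R)}f_0\leq m_1(o)+CA(T).
\]
Divide by $A(T)$, let $T\to\infty$, and then let $R\to\infty$. This proves the first part.

Suppose that $X$ is nonparabolic. Then $A$ is bounded, so $m(o)$ is finite and the right hand side of \eqref{eq AT} tends to zero. Letting $T\to\infty$ in Lemma \ref{lem basic}, we get
\[
2\int_XG(o,x)f_0(x)\,dx=2\int_0^\infty P_tf_0(o)\,dt\leq m(o).
\]
This is the first inequality in the second part. The other one follows by restricting the integral to $t\in[R^2/2,R^2]$ and using \eqref{eq avg}. \hfill$\square$

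\subsection{Consequences for group actions}

\begin{lemma}\label{lem groups}
Let a discrete group $\Gamma$ act freely, properly and isometrically on $X$. Suppose that $\Rm(o)\neq0$.
\begin{enumerate}
\item If $X$ is parabolic, then $\Gamma$ is finite.
\item If $X$ is nonparabolic, then $\sum_{g\in\Gamma\setminus\{1\}}G(o,go)<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $r>0$ so that the balls $B(go,2r)$ are pairwise disjoint. The balls $B(go,r)$ all have the same positive energy. So the first claim follows from the first part of Theorem \ref{thm curv}.

For $g\neq1$, the function $G(o,\cdot)$ is positive and harmonic on $B(go,2r)$. By the gradient estimate, it is at least $C^{-1}G(o,go)$ on $B(go,r)$. So the second claim follows from the second part of Theorem \ref{thm curv}.
\end{proof}

\section{Deck transformations at infinity}\label{sec deck}

Until Subsection \ref{sec proof main}, we assume that $X$ is a complete, simply connected, nonparabolic hyperk\"ahler four-manifold. We assume that a nontrivial discrete group $\Gamma$ acts on $X$ freely and properly, by automorphisms. Then $\Gamma$ is countable. We fix $o\in X$, and write $d_g(x)=d(x,gx)$.

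\subsection{The Green's function along an orbit}

\begin{proposition}\label{prop const}
For every $g\in\Gamma\setminus\{1\}$, the function $x\mapsto G(x,gx)$ is a positive constant $c_g$.
\end{proposition}
\begin{proof}
As $T\to\infty$, the functions $h^g_T$ converge locally uniformly to $G(x,gx)$. Also, $0\leq f^g_T\leq2K_T(x,gx)\to0$ locally uniformly. So by \eqref{eq hT}, the function $G(x,gx)$ is harmonic. It is positive, and therefore constant.
\end{proof}

Combining this with \eqref{eq G lower}, we find that for all $x\in X$,
\begin{equation}\label{eq disp}
d_g(x)\geq\delta_g:=(4\pi^2c_g)^{-1/2}\qquad\text{and}\qquad V\bigl(x,d_g(x)\bigr)\geq\frac{d_g(x)^2}{C\,c_g}.
\end{equation}
There is also an upper bound for the displacement at most points.

\begin{lemma}\label{lem most}
For every $g\in\Gamma\setminus\{1\}$, there is a number $D_g$ such that
\[
\lim_{R\to\infty}\frac{\vol\{x\in B(o,R):d_g(x)>D_g\}}{V(o,R)}=0.
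\]
\end{lemma}
\begin{proof}
The function $h=h^g_1$ is subharmonic by \eqref{eq hT}, and $0<h\leq c_g$. Let $s$ be its supremum. We first show that its means over large balls tend to $s$, a property of bounded subharmonic functions due to Li \cite{Li}. By Lemma \ref{lem super}, $P_t(s-h)\leq s-h$. So by \eqref{eq avg}, for every $x\in X$ and $R>d(o,x)$,
\[
\avg_{B(o,R)}(s-h)\leq C\,(s-h(x)).
\]
The right hand side can be made arbitrarily small by the choice of $x$. Hence the left hand side tends to zero as $R\to\infty$. In particular, the proportion of $B(o,R)$ on which $h\leq s/2$ tends to zero.

Now suppose that $d=d_g(x)\geq1$. For $t\leq1$, the Bishop--Gromov theorem and \eqref{eq disp} give
\[
V(x,\sqrt t)\geq\frac{t^2}{d^4}V(x,d)\geq\frac{t^2}{C\,c_g\,d^2}.
\]
So by \eqref{eq LY},
\[
h(x)\leq C\,c_g\,d^2\int_0^1t^{-2}e^{-d^2/5t}\,dt=5C\,c_g\,e^{-d^2/5}.
\]
Choose $D_g\geq1$ so that the last expression is at most $s/2$ for $d>D_g$.
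\end{proof}

\subsection{A flat limit}

We view $\R^4$ and $\R^3\times(\R/\ell\Z)$ as abelian groups. If $Z$ is one of these, then its Green's function is $\gamma(z'-z)$ for an even function $\gamma$. On $\R^4$, we have $\gamma(z)=(4\pi^2|z|^2)^{-1}$. On $\R^3\times(\R/\ell\Z)$, summing over translates gives
\begin{equation}\label{eq gamma}
\gamma(w,\theta)=\frac{1}{4\pi\ell|w|}\cdot\frac{\sinh(2\pi|w|/\ell)}{\cosh(2\pi|w|/\ell)-\cos(2\pi\theta/\ell)}.
\end{equation}
For $w=0$ and $\theta\neq0$, this is to be read as its limit, $\bigl(2\ell^2(1-\cos(2\pi\theta/\ell))\bigr)^{-1}$.

\begin{proposition}\label{prop limit}
There are points $x_i\in X$, an injective homomorphism $v\colon\Gamma\to Z$ and a number $b\in\R$, where $Z$ is $\R^4$ or $\R^3\times(\R/\ell\Z)$, with the following properties.
\begin{enumerate}
\item The pointed manifolds $(X,x_i)$ converge smoothly to $(Z,0)$.
\item Each $g\in\Gamma$ converges to translation by $v(g)$.
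\item The Green's function of $X$ converges to $\gamma(z'-z)+b$, in $C^1$ on compact subsets of $Z\times Z$ that miss the diagonal.
\end{enumerate}
In particular,
\begin{equation}\label{eq cg}
c_g=\gamma(v(g))+b\qquad\text{for all }g\neq1.
\end{equation}
\end{proposition}
\begin{proof}
Enumerate the nontrivial elements of $\Gamma$ as $g_1,g_2,\ldots$, with repetitions if $\Gamma$ is finite. Fix $i\geq1$. For $R\geq i$, Fubini's theorem, the Bishop--Gromov theorem and Theorem \ref{thm curv} give
\[
\avg_{x\in B(o,R)}\int_{B(x,i)}|\Rm|^2\leq C\,i^4\avg_{B(o,2R)}|\Rm|^2\leq\frac{C\,i^4\,m(o)}{R^2}.
\]
Take $R$ large and use Lemma \ref{lem most}. We obtain a point $x_i$ such that
\[
\int_{B(x_i,i)}|\Rm|^2\leq\frac1i\qquad\text{and}\qquad d_{g_j}(x_i)\leq D_{g_j}\ \text{ for all }j\leq i.
\]

By \eqref{eq disp}, the volumes $V(x_i,D_{g_1})$ have a positive lower bound. So for each fixed $r$, the volumes of unit balls centred in $B(x_i,r)$ have a positive lower bound independent of $i$. By \eqref{eq eps}, the curvature tends to zero uniformly on $B(x_i,r)$. The injectivity radius is then bounded below on these balls \cite{CGT}. Hence a subsequence of $(X,x_i)$ converges smoothly, together with the parallel tensors $I_a$, to a complete, flat hyperk\"ahler manifold $(Z,0)$. By Lemma \ref{lem flat}, $Z=\R^4/\Lambda$.

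Each $g\in\Gamma$ is an isometry with $d_g(x_i)$ bounded. By the Arzel\`a--Ascoli theorem and a diagonal argument, we may assume that each $g$ converges to an automorphism of $Z$. This defines an action of $\Gamma$ on $Z$. If $g\neq1$, then its limit moves every point by at least $\delta_g$. So by Lemma \ref{lem flat}, it is translation by a nonzero element $v(g)\in Z$.

For $t\geq D_{g_1}^2$, we have $K_t(x_i,g_1x_i)\geq C^{-1}/V(x_i,\sqrt t)$. Therefore,
\begin{equation}\label{eq tail}
\int_{D_{g_1}^2}^\infty\frac{dt}{V(x_i,\sqrt t)}\leq C\,c_{g_1}\qquad\text{for all }i.
\end{equation}
By Fatou's lemma, $Z$ is nonparabolic. So $\Lambda$ has rank at most one.

It remains to prove the third property. For $t>0$, the heat kernel of $X$ converges locally smoothly to that of $Z$. Indeed, \eqref{eq LY} and interior estimates give convergent subsequences. The Gaussian upper bound shows that every limit is a nonnegative fundamental solution on $Z$, and there is only one of these.

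Fix a compact subset of $Z\times Z$ that misses the diagonal, and consider the differential of $\int K_t\,dt$ on it. By \eqref{eq grad}, the contribution of $t\leq\varepsilon$ tends to zero with $\varepsilon$, uniformly in $i$. By \eqref{eq grad}, \eqref{eq BG} and \eqref{eq tail}, the contribution of $t\geq T$ is $O(T^{-1/2})$, uniformly in $i$. So $dG$ converges to the differential of $\gamma(z'-z)$. The complement of the diagonal is connected, and $G(x_i,g_1x_i)=c_{g_1}$ is independent of $i$. Hence $G$ converges to $\gamma(z'-z)+b$, with $b=c_{g_1}-\gamma(v(g_1))$.
\end{proof}

\subsection{An exact one-form}

For $g\in\Gamma\setminus\{1\}$, set
\[
\eta^g=\int_0^\infty\eta^g_t\,dt=(d_x-d_y)\,G(x,gy)\big|_{y=x}.
\]
By Proposition \ref{prop const}, $(d_x+d_y)G(x,gy)$ vanishes on the diagonal. Hence
\begin{equation}\label{eq eta}
\eta^g_x=2\,d_xG(x,y)\big|_{y=gx}.
\end{equation}

\begin{lemma}\label{lem exact}
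The one-form $\eta^g$ is exact.
\end{lemma}
\begin{proof}
Write $\eta=\eta^g$. The function $G(\cdot,gx)$ is positive and harmonic on $B(x,\delta_g)$, and equals $c_g$ at $x$. So by \eqref{eq eta} and the gradient estimate, $|\eta|\leq Cc_g/\delta_g$ on $X$.

By \eqref{eq Kato}, $q_t$ tends to zero both as $t\downarrow0$ and as $t\to\infty$. Integrating \eqref{eq id2} and \eqref{eq id3} over $t$, we find that $d^*\eta=0$ and $d^-\eta=0$. Then $d\eta$ is closed and self-dual, so $d^*d\eta=0$. Hence $\Delta\eta=0$.

Write $d\eta=\sum_{a=1}^3\varphi_a\omega_a$. Each $\varphi_a$ is a constant multiple of $d^*(I_a\eta)$. Since $\Delta$ commutes with $d^*$ and $I_a$, the functions $\varphi_a$ are harmonic. For a compactly supported Lipschitz function $\chi$, pairing $\Delta\eta=0$ with $\chi^2\eta$ gives
\[
\int_X\chi^2|\nabla\eta|^2\leq4\int_X|d\chi|^2|\eta|^2.
\]
Take $\chi$ equal to $1$ on $B(x,R)$ and supported in $B(x,2R)$, with $|d\chi|\leq 2/R$. By the mean value inequality and volume doubling,
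\[
\varphi_a(x)^2\leq C\avg_{B(x,R)}|\nabla\eta|^2\leq CR^{-2}\sup_X|\eta|^2.
\]
Letting $R\to\infty$ shows that $d\eta=0$. Since $X$ is simply connected, $\eta$ is exact.
\end{proof}

\begin{lemma}\label{lem angle}
If $Z=\R^3\times(\R/\ell\Z)$, then $v(\Gamma)\subset\R^3\times\{0,\ell/2\}$.
\end{lemma}
\begin{proof}
Let $g\neq1$. By \eqref{eq eta} and Proposition \ref{prop limit}, the form $\eta^g$ converges on compact subsets of $Z$ to the translation-invariant form $-2\,(d\gamma)_{v(g)}$. The circle $\{0\}\times\R/\ell\Z$ corresponds to loops in $X$, and $\eta^g$ has period zero over these by Lemma \ref{lem exact}. So $\partial_\theta\gamma(v(g))=0$. By \eqref{eq gamma}, this derivative vanishes only where $\sin(2\pi\theta/\ell)=0$.
\end{proof}

\subsection{The order of the deck group}

\begin{proposition}\label{prop nonpar}
If $X$ is not flat, then $\Gamma$ has order two.
\end{proposition}
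\begin{proof}
Choose the base point $o$ so that $\Rm(o)\neq0$. Suppose that $g\in\Gamma$ has infinite order, and write $v=v(g)$. If $Z=\R^3\times(\R/\ell\Z)$, then the $\R^3$-component of $v$ is nonzero, by Lemma \ref{lem angle} and injectivity. So for either choice of $Z$, we have $\gamma(nv)\to0$ as $n\to\infty$. Since the action is proper, we also have $c_{g^n}=G(o,g^no)\to0$. By \eqref{eq cg}, it follows that $b=0$, and that
\begin{equation}\label{eq orbit}
G(o,g^no)=\gamma(nv)\qquad\text{for all }n\geq1.
\end{equation}

Suppose first that $Z=\R^3\times(\R/\ell\Z)$. By \eqref{eq gamma}, $n\gamma(nv)$ tends to a positive limit. So $\sum_nG(o,g^no)=\infty$, which contradicts Lemma \ref{lem groups}.

Suppose next that $Z=\R^4$. For every $i$, the triangle inequality gives
\[
d(o,g^no)\leq n\,d_g(x_i)+2\,d(o,x_i).
\]
Since $d_g(x_i)\to|v|$, we get $\limsup_nd(o,g^no)/n\leq|v|$. So by \eqref{eq orbit},
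\[
\limsup_{n\to\infty}\,4\pi^2d(o,g^no)^2\,G(o,g^no)=\limsup_{n\to\infty}\frac{d(o,g^no)^2}{n^2|v|^2}\leq1.
\]
This contradicts Lemma \ref{lem strict}.

We conclude that $v(\Gamma)$ is a nontrivial torsion subgroup of $Z$. So $Z=\R^3\times(\R/\ell\Z)$, and $v(\Gamma)$ lies in the circle factor. By Lemma \ref{lem angle}, it has order two.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{sec proof main}

The flat case is Lemma \ref{lem flat}. Suppose that $M$ is not flat. Let $X$ be its universal cover, with deck group $\Gamma=\pi_1(M)$. There are three cases.

Suppose that $X$ is compact, and that there is an element $g\neq1$ in $\Gamma$. Integrating \eqref{eq hT} over $X$ gives $\int_Xf^g_T=0$ for all $T$. But $X$ has no nonzero harmonic one-forms, so $f^g_T\to1/\vol(X)$ uniformly as $T\to\infty$. This is a contradiction, so $\Gamma$ is trivial.

Suppose that $X$ is noncompact and nonparabolic. Then $\Gamma$ has order at most two, by Proposition \ref{prop nonpar}.

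Suppose that $X$ is noncompact and parabolic. Then $\Gamma$ is finite by Lemma \ref{lem groups}, so $M$ is noncompact. Balls in $M$ have at most the volume of the corresponding balls in $X$, so $M$ is parabolic. By Theorem \ref{thm curv}, $M$ has finite energy. Being parabolic, it is not of type ALE or ALF. So by Theorem \ref{thm instantons}, it is diffeomorphic to the complement of a fibre in a rational elliptic surface. By Lemma \ref{lem RES}, $\Gamma$ has order at most three. \hfill$\square$

\medskip\noindent\emph{Proof of Corollary \ref{cor half flat}.}
On the cover of $N$ with fundamental group $\ker\rho$, the bundle $\Lambda^+$ has a parallel orthonormal frame. So this cover is hyperk\"ahler, and $\ker\rho$ has order at most three by Theorem \ref{thm main}. Hence $\pi_1(N)$ is finite if the image of $\rho$ is.

Suppose that $N$ is parabolic. Its universal cover $X$ is hyperk\"ahler. Choose $o\in X$ with $\Rm(o)\neq0$. The heat kernel of $N$, on the diagonal at the image of $o$, equals $\sum_{g\in\pi_1(N)}K_t(o,go)$. If $X$ were nonparabolic, then this sum would be integrable over $t\geq1$, by the second part of Lemma \ref{lem groups}. That contradicts parabolicity of $N$. So $X$ is parabolic, and $\pi_1(N)$ is finite by the first part of Lemma \ref{lem groups}. \hfill$\square$

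\end{document}
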